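\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\newtheorem{cor}{Corollary}
\newtheorem{probl}{Problem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\cube}{\{0,1\}^n}
\newcommand{\Inv}{\mathsf{Inv}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ev}{\mathcal{E}}

\begin{document}

\title{Nearly $n\log n$ Lower Bounds for Counting Circuits with Negations
and for Nondeterministic Branching Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $\{+,\times\}$-circuits on $0$-$1$ inputs that may use negated variables as inputs. Without a bound on the degree, they are as powerful as general boolean circuits. We show that every such circuit of polynomial or quasi-polynomial size that counts, or merely decides, one bit of the inverse in $\FF_{2^n}$ has degree $\Omega(n\log n/(\log\log n)^4)$. The same bound holds for the length of unrestricted \emph{nondeterministic} boolean branching programs of this size. Lengths near $n\log n$ had been reached under syntactic restrictions or over large domains. For general boolean programs, the bound of Beame, Saks, Sun and Vee is $\Omega(n\sqrt{\log n/\log\log n})$, and it does not allow nondeterminism. The main tool is a structure theorem for dense intersections of DNFs, proved by an entropy argument along a binary tree.\\[2ex]
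\noindent{\bf Keywords:} counting circuits, negation, degree, branching programs, time-space tradeoffs, lower bounds
\end{abstract}

\section{Introduction}

A \emph{circuit with negations} is a directed acyclic graph whose input nodes hold literals $x_i$, $\bar x_i$ or constants $0,1$, and whose other nodes are sum and product gates of fanin two. Its \emph{size} is the number of nodes. It \emph{produces} a formal polynomial $F$ in the $2n$ literals, which we evaluate on $0$-$1$ inputs with $\bar x_i=1-x_i$. Adapting the terminology of Jukna~\cite{Juk15}, we say that for a function $f:\cube\to\{0,1\}$ the circuit
\begin{itemize}
\item \emph{counts} $f$, if $F(x)=f(x)$ for all $x\in\cube$;
\item \emph{decides} $f$, if $F(x)\neq0$ exactly when $f(x)=1$;
\item \emph{decides $f$ with degree $D$}, if it decides $f$ and every $x\in f^{-1}(1)$ satisfies some monomial of $F$ of degree at most $D$.
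\end{itemize}
A circuit that counts $f$ and produces a polynomial of degree at most $D$ decides $f$ with degree~$D$. Every function can be counted with degree $n$, in exponential size.

Jukna~\cite{Juk15} showed that lower-bounds arguments for monotone arithmetic circuits survive the axiom $x^2=x$. The reason is that the supports of the produced monomials are still determined by the target polynomial. He also pointed out that subtraction gives counting circuits the full power of boolean circuits. Negated inputs already have this effect, since deciding circuits with negations are just DeMorgan circuits. The new axiom is $x\bar x=0$, and it lets the circuit produce arbitrary contradictory monomials free of charge. We allow both axioms without any restriction, and ask how large the degree of a small circuit must be.

This question contains the time-space tradeoff problem for nondeterministic computation. A \emph{nondeterministic branching program} is a directed graph with a source and a target, in which some edges are labeled by literals. Its \emph{size} is the number of nodes. It accepts $x$ if all labels on some source-target path are true on $x$. It has \emph{length} $D$ if every accepted input has such a path with at most $D$ labeled edges. Paths play the role of monomials, and length plays the role of degree.

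Lower bounds for long programs have been proved in three situations.
\begin{itemize}
\item \emph{Syntactic restrictions.} Borodin, Razborov and Smolensky~\cite{BRS} treat nondeterministic programs in which every path, even a contradictory one, reads each variable at most $c\log n$ times. Babai, Nisan and Szegedy~\cite{BNS} reach length $c\,n\log^2n$ for oblivious programs.
\item \emph{Large domains.} Nondeterministic programs can be handled when the variables take many values~\cite{BJS,Juk09}. These arguments reach length of order $n\log n$.
\item \emph{No nondeterminism.} Ajtai~\cite{Ajt} proved exponential lower bounds for deterministic boolean programs of linear length. Beame, Saks, Sun and Vee~\cite{BSSV} extended this to randomized programs, and showed that size $2^S$ forces length $\Omega(n\sqrt{\log(n/S)/\log\log(n/S)})$.
\end{itemize}
None of these arguments applies to general nondeterministic boolean programs. Such a program may, for example, first read the ones of the input and then the zeros. The set of variables read in the first half then determines the input, and the usual cut-and-paste argument gives nothing. Cook, Edmonds, Medabalimi and Pitassi~\cite{CEMP} handled \emph{semantic read-once} programs, which have length at most $n$, over a domain of size three; see also~\cite{Juk12}. We know of no published superpolynomial bound over $\{0,1\}$ even for this model. This leaves two questions.
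\begin{enumerate}
\item Can one reach length close to $n\log n$ for boolean programs that are nondeterministic and have no syntactic restriction?
\item Can the same be done for the degree of circuits?
\end{enumerate}
We show that the answer to both is yes, up to a factor of $(\log\log n)^4$.

\section{Results}

Logarithms are to base two. Identify $\cube$ with the field $\FF_{2^n}$ using any basis, so that $+$ on vectors is addition modulo $2$. Let $\Tr:\FF_{2^n}\to\FF_2$ be the trace, and put
\[
\Inv_n(x)=\Tr(x^{-1}),\qquad\text{where } 0^{-1}=0 .
\]
This function is computable in polynomial time, and it accepts exactly half of all inputs.

\begin{thm}\label{thm:main}
There is a constant $c>0$ such that the following holds for all sufficiently large $n$, all $r\geq2$ and all $s\geq n$. Suppose that $\Inv_n$ is decided with degree $rn$ by a circuit with negations of size at most $s$, or is computed by a nondeterministic branching program of length $rn$ and size at most $s$. Then
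\begin{equation}\label{eq:main}
r\,(\log r)^2\,\bigl(\log\log s+\log r\cdot\log\log n\bigr)\geq c\log n\,.
\end{equation}
\end{thm}

The proof has three ingredients. The first reduces both models to intersections of DNFs. It is a variant of known decompositions of branching programs~\cite{BRS,BJS} and of monotone circuits~\cite{Hya,Val,Juk15}. A \emph{term} $T$ is a non-contradictory AND of literals, and $\var(T)\subseteq[n]$ is the set of its variables. A DNF has \emph{width} $w$ if each of its terms has at most $w$ variables. We identify a DNF with the set of inputs it accepts.

\begin{lem}\label{lem:cover}
Let $w\geq2$, and let $k\geq 2D/w+1$ be an integer. Suppose that $f$ has a circuit with negations of size $s$ deciding it with degree $D$, or a nondeterministic branching program of size $s$ and length $D$. Then $f^{-1}(1)$ is a union of at most $s^k$ sets $\Phi_1\cap\dots\cap\Phi_k$, where the $\Phi_l$ are DNFs of width $w$.
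\end{lem}

The second ingredient is the only further property of $\Inv_n$ that we use. A \emph{walk} of length $d$ is a sequence $b=(t_1,\dots,t_d)\in[n]^d$. Its \emph{shift} is the vector $\hat b=e_{t_1}+\dots+e_{t_d}$, where $e_t$ is the $t$-th unit vector. A \emph{random walk} is a uniformly distributed one. A walk \emph{avoids} a set $S$ if no $t_i$ lies in $S$, and it avoids a term $T$ if it avoids $\var(T)$.

\begin{lem}\label{lem:cyl}
Let $d\leq\sqrt n$ be a positive multiple of $4$. Let $y\in\cube$ be uniform, and let $b_1,\dots,b_4$ be random walks of lengths at least $d/2$, all five being independent. Let $\Ev=\Ev_1\cap\dots\cap\Ev_4$, where the event $\Ev_i$ is determined by $y$ and the three walks other than $b_i$. If $\Inv_n(y+\hat b_1+\dots+\hat b_4)=1$ throughout $\Ev$, then $\Pr[\Ev]\leq2n^{-d/128}$.
\end{lem}

The third ingredient is the main one. Take a point $x$ in a dense intersection of DNFs, and flip $d$ random bits. We want to look only at the new point and name a term that certifies almost all of the DNFs at $x$. The \emph{density} of a set $X\subseteq\cube$ is $|X|/2^n$.

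\begin{thm}\label{thm:dec}
Let $0<\gamma\leq1/600$ and $\kappa\geq1$, and let $k\geq2$ be a power of two. Let $\Phi_1,\dots,\Phi_k$ be DNFs of width $\gamma n$ whose intersection $X$ has density at least $2^{-\kappa}$. Then there are a power of two $d\geq4$ and a number $\Delta\geq1$ with
\[
\log d=O\Bigl(\log\frac\kappa\gamma+\log k\cdot\log\frac{\log n}\gamma\Bigr),\qquad
\Delta=O\Bigl(1+\gamma k\log\frac1\gamma\cdot\log k\cdot\log d\Bigr),
\]
a set $\sigma\subseteq[k]$ with $|\sigma|\leq795\gamma k$, and a map $g$ from $\cube$ to terms, with the following properties.
\begin{itemize}
\item[\rm(i)] Every term $g(z)$ implies all $\Phi_l$ with $l\notin\sigma$.
\item[\rm(ii)] For a uniform $x\in\cube$, an independent random walk $b$ of length $d$, and $z=x+\hat b$,
\[
\Pr\bigl[x\in X,\ z\text{ satisfies }g(z),\ b\text{ avoids }g(z)\bigr]\geq2^{-d\Delta}.
\]
\end{itemize}
\end{thm}

\begin{rem}
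The loss $\Delta$ per flipped bit is nearly linear in the total relative width $\gamma k$. Lemma~\ref{lem:cyl} gains $\Omega(\log n)$ per flipped bit. Comparing the two gives Theorem~\ref{thm:main}. It matters that four walks suffice for every $k$. An argument with a separate walk for each DNF would lose a factor $2^{\Omega(k)}$ in the exponent of Lemma~\ref{lem:cyl}, and so could not pass length $n\log\log n$.
\end{rem}

\section{Some Applications}

\begin{cor}\label{cor:deg}
Consider circuits with negations that count or decide $\Inv_n$.
\begin{itemize}
\item[\rm(i)] Size $2^{(\log n)^{O(1)}}$ requires degree $\Omega(n\log n/(\log\log n)^4)$.
\item[\rm(ii)] For fixed $0<\epsilon<1$, degree $n(\log n)^{1-\epsilon}$ requires size at least $2^{2^{(\log n)^{\epsilon-o(1)}}}$.
\item[\rm(iii)] Degree $O(n)$ requires size $2^{n^{\Omega(1)}}$.
\end{itemize}
The same holds for nondeterministic branching programs, with length in place of degree.
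\end{cor}

\begin{proof}
We may assume that $2\leq r\leq\log n$. The left-hand side of \eqref{eq:main} is then at most $r(\log\log n)^2(\log\log s+(\log\log n)^2)$, which gives (i) and (ii). For (iii), take $r$ constant in~\eqref{eq:main}.
\end{proof}

A program is \emph{semantic read-$r$} if no non-contradictory source-target path reads a variable more than $r$ times. Such a program has length $rn$. So Corollary~\ref{cor:deg} gives superpolynomial bounds for boolean semantic read-$r$ programs for all $r\leq c'\log n/(\log\log n)^4$, where $c'>0$ is a constant. This is nearly the range that \cite{BRS} covers in the syntactic model.

A nondeterministic machine with $S\geq\log n$ bits of memory, making $D$ queries to a read-only input, yields a program of size $2^{O(S)}$ and length $D$. Hence we obtain the following.

\begin{cor}
Every nondeterministic random-access machine, uniform or not, that computes $\Inv_n$ in polylogarithmic space needs time $\Omega(n\log n/(\log\log n)^4)$.
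\end{cor}

We now give the proofs.

\section{Proof of Lemma~\ref{lem:cover}}

Consider a circuit first. A \emph{parse tree} for a node $u$ is obtained by unfolding the circuit from $u$, keeping one input of each sum gate and both inputs of each product gate. We allow the unfolding to stop at any node.

Take a sequence $u_1,\dots,u_k$ of nodes in which $u_k$ is the output. Put a term $T$ with at most $w$ variables into $\Phi_l$ if $u_l$ has a parse tree whose leaves are all literals of $T$, constants $1$, or nodes among $u_1,\dots,u_{l-1}$. If $x$ lies in all $\Phi_l$, then by induction every $u_l$ is nonzero on $x$, and so $f(x)=1$.

Conversely, let $f(x)=1$. Then the output has a parse tree whose leaves are constants $1$ and at most $D$ occurrences of literals true on $x$. While the tree has more than $w$ literal leaves, choose a lowest vertex with more than $w/2$ literal leaves below it. This vertex has at most $w$ of them. Record its gate as the next $u_l$, and cut off everything below it. There are at most $2D/w$ such steps. Finish by recording the output, repeated until the sequence has length $k$. For this sequence, $x$ lies in all $\Phi_l$.

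For a branching program, let $u_0$ be the source and $u_k$ the target. Let $\Phi_l$ consist of the terms read along the non-contradictory paths from $u_{l-1}$ to $u_l$ that have at most $w$ labeled edges. Every accepting path with at most $D$ labeled edges splits into $k$ such paths, some possibly empty.

In both cases there are at most $s^k$ sequences. \qed

\section{Proof of Lemma~\ref{lem:cyl}}

Write $K=\FF_{2^n}$, $\psi(x)=(-1)^{\Tr(x)}$ and $\chi(x)=\psi(x^{-1})$. We use two known facts.

The first is the bound on Kloosterman sums~\cite[Chapter~5]{LN}. If $\alpha,\beta\in K$ are not both zero, then $|\sum_{u\neq0}\psi(\alpha/u+\beta u)|\leq2\cdot2^{n/2}$.

The second is the Cauchy--Schwarz inequality for cylinder intersections~\cite{BNS,Raz}. Let $b_1,\dots,b_4$ be independent random variables. Let $h$ and $\varphi_1,\dots,\varphi_4$ be real functions of them, where $|\varphi_i|\leq1$ and $\varphi_i$ does not depend on $b_i$. Then
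\begin{equation}\label{eq:bns}
\bigl|\E\,h\varphi_1\varphi_2\varphi_3\varphi_4\bigr|^{16}\leq\E\prod_{\varepsilon\in\{0,1\}^4}h(b_1^{\varepsilon_1},\dots,b_4^{\varepsilon_4}),
\end{equation}
where $b_i^0,b_i^1$ are independent copies of $b_i$.

\begin{clm}\label{clm:kloo}
If $W\subseteq K$ is a $4$-dimensional $\FF_2$-subspace, then $\bigl|\E_y\prod_{v\in W}\chi(y+v)\bigr|\leq64\cdot2^{-n/2}$.
\end{clm}

\begin{proof}
The polynomial $L(y)=\prod_{v\in W}(y+v)$ is linearized~\cite[Chapter~3]{LN}. So it defines an $\FF_2$-linear map with kernel $W$, and its formal derivative is a constant $\alpha\neq0$. For $y\notin W$ we get $\sum_{v\in W}(y+v)^{-1}=\alpha/L(y)$. The image $L(K)$ has an orthogonal complement $L(K)^\perp$ of size $16$ with respect to the trace form. Hence
\[
\sum_{y\notin W}\prod_{v\in W}\chi(y+v)=16\sum_{u\in L(K)\setminus\{0\}}\psi(\alpha/u)=\sum_{\beta\in L(K)^\perp}\ \sum_{u\neq0}\psi(\alpha/u+\beta u).
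\]
This is at most $32\cdot2^{n/2}$ in absolute value. The points $y\in W$ contribute at most $16$.
\end{proof}

Let $j=d/2$, an even number. By Fourier inversion, the shift of a random walk of length at least $j$ takes any given value with probability at most $\E_{\xi\in\cube}(1-2|\xi|/n)^j$. This is the probability that a random walk of length $j$ has shift $0$. The steps of such a walk can be matched into equal pairs, so this probability is at most $(j/n)^{j/2}\leq n^{-d/8}$.

For each fixed $y$, apply \eqref{eq:bns} to $h=\chi(y+\hat b_1+\dots+\hat b_4)$ and the indicators of the $\Ev_i$. Then average over $y$. Since $h=-1$ on $\Ev$, Jensen's inequality gives
\[
\Pr[\Ev]^{16}\leq\E\prod_{\varepsilon\in\{0,1\}^4}\chi\bigl(y+\hat b_1^{\varepsilon_1}+\dots+\hat b_4^{\varepsilon_4}\bigr).
\]
The four vectors $\hat b_i^0+\hat b_i^1$ are linearly dependent with probability at most $15n^{-d/8}$. Otherwise, Claim~\ref{clm:kloo} bounds the average over $y$ by $64\cdot2^{-n/2}\leq64n^{-d/8}$. Thus $\Pr[\Ev]^{16}\leq79n^{-d/8}$, and the lemma follows. \qed

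\section{Proof of Theorem~\ref{thm:dec}}

We write $H$ for Shannon entropy. Order the terms of each $\Phi_l$ arbitrarily. For $x\in X$, let $T_l(x)$ be the first term of $\Phi_l$ that $x$ satisfies.

Here is the plan. For one DNF, we find a random point near $x$ whose entropy, given the term, barely grows when one suitable bit is flipped. A doubling inequality extends this from one flip to a long walk. For a long walk, the difference between $x$ and the nearby point is negligible, so statements about two groups of DNFs can be added. Stopping the walk at a suitable time returns us to a statement about one flip, now for the union of the groups. We repeat this along a binary tree.

\subsection{Random subcubes}

Related statements about dense sets in random subcubes are used in top-down lower bounds for bounded-depth circuits~\cite{GRSS,Kor}.

\begin{lem}\label{lem:pair}
Let $Y\subseteq\cube$ have density $\mu$. For each $x\in Y$, let $S(x)\subseteq[n]$ have at most $\eta n$ elements. Choose $x\in\cube$, $b=(t_1,\dots,t_m)\in[n]^m$ and $\varepsilon\in\{0,1\}^m$ uniformly and independently, and put $x'=x+\sum_i\varepsilon_ie_{t_i}$. Then
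\[
\Pr\bigl[x,x'\in Y\text{ and }b\text{ avoids }S(x)\cup S(x')\bigr]\geq\mu^2(1-\eta)^{2m}.
\]
\end{lem}

\begin{proof}
Fix $b$, and let $Y_b$ consist of all $x\in Y$ for which $b$ avoids $S(x)$. Let $\mu_b$ be its density. The points $x,x'$ are independent uniform points of a random coset of the span of $e_{t_1},\dots,e_{t_m}$. So both lie in $Y_b$ with probability at least $\mu_b^2$. Finally, $\E\,\mu_b^2\geq(\E\,\mu_b)^2$ and $\E\,\mu_b\geq\mu(1-\eta)^m$.
\end{proof}

\subsection{One DNF}

Let $d_0$ be the least power of two with $d_0\geq(\kappa+\log(1/\gamma))/\gamma$. In this subsection we fix $l$, take $x$ uniform in $X$, and write $T=T_l(x)$.

\begin{lem}\label{lem:leaf}
There are a random point $y$, always within Hamming distance $d_0$ of $x$, and a set $B\supseteq\var(T)$ determined by $(y,T)$, such that for an independent uniform $t\in[n]$,
\[
\Pr[t\in B]\leq265\gamma\qquad\text{and}\qquad H(y+e_t\mid T,\,t\notin B)-H(y\mid T,\,t\notin B)\leq700\gamma\,.
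\]
\end{lem}

\begin{proof}
For a nonnegative function $w$ on pairs (point, term), put
\[
\aff(w)=\frac1n\sum_{y,T}\ \sum_{t\notin\var(T)}\sqrt{w(y,T)\,w(y+e_t,T)}\,.
\]
This functional is positively homogeneous, and it is superadditive by Cauchy--Schwarz.

\emph{Step 1: a smooth distribution near a given subset.} Let $Y\subseteq X$ satisfy $|Y|\geq\gamma|X|$. Its density $\mu$ is then at least $2^{-\gamma d_0}$. Put $Y_T=\{x\in Y:T_l(x)=T\}$. We find a probability distribution $w$ with $\aff(w)\geq1-10\gamma$ such that $w(y,T)>0$ only if $y$ is within distance $d_0$ of $Y_T$.

Consider the operators
\[
(A_T\varphi)(y)=\frac1n\sum_{t\notin\var(T)}\frac{\varphi(y)+\varphi(y+e_t)}2\,.
\]
They are symmetric, have nonnegative entries, and have eigenvalues in $[0,1]$. With $\langle\varphi,\varphi'\rangle=\E_y\varphi(y)\varphi'(y)$, let $\alpha_j=\sum_T\langle1_{Y_T},A_T^j1_{Y_T}\rangle$. This sequence is nonincreasing, and $\alpha_0=\mu$.

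Suppose that $x,x'\in Y$ differ only outside $\var(T_l(x))\cup\var(T_l(x'))$. Then each of them satisfies the term of the other. Both terms are first satisfied terms, so they are equal. (This observation is familiar from the analysis of decision lists; see, e.g.,~\cite{LWZ}.) Lemma~\ref{lem:pair} with $m=2d_0$ therefore gives $\alpha_{2d_0}\geq\mu^2(1-\gamma)^{4d_0}$. Hence, for some $j<d_0$,
\[
\frac{\alpha_{2j+1}}{\alpha_{2j}}\geq\frac{\alpha_{2j+2}}{\alpha_{2j}}\geq\mu^{1/d_0}(1-\gamma)^4\geq1-5\gamma\,.
\]
Let $w(y,T)$ be proportional to $(A_T^j1_{Y_T})(y)^2$. Then $\alpha_{2j+1}/\alpha_{2j}\leq(1+\aff(w))/2$, so $w$ is as required.

\emph{Step 2: making $x$ uniform.} We build a measure on pairs $(x,y)$ in which no $x\in X$ receives mass above $1/|X|$. Start with the zero measure, and let $Y$ be the set of points whose mass is still below $1/|X|$.

While $|Y|\geq\gamma|X|$, take $w$ from Step~1. For each $(y,T)$ in its support, choose some $x\in Y_T$ within distance $d_0$ of $y$, and add mass $\lambda w(y,T)$ to $(x,y)$. Here $\lambda$ is as large as the constraints allow. Each round removes at least one point from $Y$. When the process stops, the missing mass is less than $\gamma$, and we put it on pairs $(x,x)$.

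This defines $y$. From now on, $w$ denotes the distribution of $(y,T)$. By superadditivity, $\aff(w)\geq(1-\gamma)(1-10\gamma)\geq1-11\gamma$.

\emph{Step 3: the set $B$.} Abbreviate $p=w(y,T)$ and $p'=w(y+e_t,T)$. By Step~2,
\begin{equation}\label{eq:hell}
\frac1n\sum_{y,T}\ \sum_{t\notin\var(T)}\bigl(\sqrt p-\sqrt{p'}\bigr)^2\leq22\gamma\,.
\end{equation}
Let $B$ consist of $\var(T)$ and all $t$ with $p'/p\notin[1/2,2]$. For the latter we have $(\sqrt p-\sqrt{p'})^2\geq p/12$. So $\Pr[t\in B]\leq\gamma+264\gamma$. In particular, the event $G=\{t\notin B\}$ has probability at least $1/2$.

The triples $(y,T,t)$ with $p>0$ and $t\notin B$ form a set that is invariant under $y\mapsto y+e_t$. On this set, $(p-p')\log(p/p')\leq7(\sqrt p-\sqrt{p'})^2$. Summing over the set and using \eqref{eq:hell},
\[
\E\Bigl[\log\frac p{p'}\Bigm|G\Bigr]=\frac1{2n\Pr[G]}\sum(p-p')\log\frac p{p'}\leq154\gamma\,.
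\]
By Gibbs' inequality, $H(y+e_t,T\mid G)\leq\E[-\log p'\mid G]$. The distribution of $(y,T)$ given $G$ is pointwise at most $w/\Pr[G]$. Hence $H(y,T\mid G)\geq\E[-\log p\mid G]-\log(1/\Pr[G])$, and $\log(1/\Pr[G])\leq530\gamma$. Subtracting the two estimates proves the lemma.
\end{proof}

\subsection{From one flip to many}

For independent summands, the increments of the entropy of a random walk decrease; see \cite{KV,Tao}. We need a version in which the steps may depend on the starting point.

\begin{lem}\label{lem:double}
Let $y\in\cube$ and $Z$ be functions of a random variable $\Omega$. Given $\Omega$, let $t_1,t_2,\dots\in[n]$ be independent and identically distributed, with $H(t_1\mid\Omega)\geq\log n-D$. Put
\[
h(m)=H(y+e_{t_1}+\dots+e_{t_m}\mid Z)-H(y\mid Z).
\]
Then $h(m)\leq m\,(h(1)+D\log m)$ whenever $m$ is a power of two.
\end{lem}

\begin{proof}
Let $a=(t_1,\dots,t_m)$ and $b=(t_{m+1},\dots,t_{2m})$. Each of the pairs $(y+\hat a,b)$ and $(y+\hat b,a)$ determines $y+\hat a+\hat b$. Together they determine $(y,a,b)$. By submodularity of entropy,
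\begin{align*}
H(y+\hat a+\hat b\mid Z)+H(y,a,b\mid Z)&\leq H(y+\hat a,b\mid Z)+H(y+\hat b,a\mid Z)\\
&\leq2H(y+\hat a\mid Z)+2m\log n\,.
\end{align*}
Also, $H(y,a,b\mid Z)\geq H(y\mid Z)+H(a,b\mid\Omega)\geq H(y\mid Z)+2m(\log n-D)$. Thus $h(2m)\leq2h(m)+2mD$, and the lemma follows by induction.
\end{proof}

The factor $D$ makes it too costly to apply this lemma to each DNF separately with the walk that we finally need. In the next subsection we apply it to groups of DNFs, with $D$ proportional to the size of the group.

\subsection{Merging along a tree}

Let $x$ be uniform in $X$. Given $x$, choose points $y_1,\dots,y_k$ independently as in Lemma~\ref{lem:leaf}, and let $B_1,\dots,B_k$ be the corresponding sets. Put $\omega=(x,y_1,\dots,y_k)$, and let $t\in[n]$ be uniform and independent of $\omega$.

Consider the dyadic intervals $I\subseteq[k]$. An interval of size $2^i$ has \emph{height} $i$. Define
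\[
\sigma_I=\{l\in I:t\in B_l\},\qquad U_I=\bigl(T_l(x)\bigr)_{l\in I\setminus\sigma_I},\qquad Z_I=(\sigma_I,U_I).
\]
Given $(\omega,\sigma_I)$, the index $t$ is uniform on the set
\[
V_I=\bigl\{t'\in[n]:\{l\in I:t'\in B_l\}=\sigma_I\bigr\}.
\]
An \emph{$I$-walk} is a walk whose steps, given $(\omega,\sigma_I)$, are drawn independently and uniformly from $V_I$. Every $I$-walk avoids all terms in $U_I$.

Let $\delta$ be the binary entropy of $265\gamma$. Then $530\gamma\leq\delta=O(\gamma\log(1/\gamma))$. Put $D_i=2^i\delta$. For $I$ of height $i$, we have
\begin{equation}\label{eq:def}
H(\sigma_I)\leq D_i\qquad\text{and}\qquad H(t\mid\omega,\sigma_I)\geq\log n-D_i\,.
\end{equation}
Let $M\geq2$ be the least power of two that is at least $4\log(n+1)/\delta$, and set
\[
d_i=M^id_0,\qquad d=d_{\log k},\qquad\Delta_i=D_i\bigl(2+i(4+2\log d)\bigr).
\]
This value of $d$ satisfies the bound in Theorem~\ref{thm:dec}.

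\begin{clm}\label{clm:tree}
For every $I$ of height $i$ there is a random point $y_I$, generated from $(\omega,\sigma_I)$ and fresh randomness, which is always within distance $d_i$ of $x$ and satisfies
\begin{equation}\label{eq:one}
H(y_I+e_t\mid Z_I)-H(y_I\mid Z_I)\leq\Delta_i\,.
\end{equation}
Moreover, if $i\geq1$ and $b$ is an $I$-walk of length $d_i$, then
\begin{equation}\label{eq:many}
H(U_I\mid x+\hat b,\sigma_I)\leq d_i(\Delta_i+D_i)\,.
\end{equation}
\end{clm}

\begin{proof}
We use induction on $i$. First let $I=\{l\}$. If $\sigma_I=\emptyset$, take $y_I=y_l$. By Lemma~\ref{lem:leaf}, this case contributes at most $700\gamma$ to \eqref{eq:one}.

The case $\sigma_I=\{l\}$ has some probability $p$, and we may assume $p>0$. Conditioned on it, $x$ has entropy at least $n-\kappa-\log(1/p)$. Add to $x$ the steps of an $I$-walk of length $d_0$, one at a time. The entropy never exceeds $n$, so some step increases it by at most $(\kappa+\log(1/p))/d_0$. Let $y_I$ be the point just before this step. Given $(\omega,\sigma_I,y_I)$, this step is distributed as $t$. So this case contributes at most $p(\kappa+\log(1/p))/d_0\leq\gamma$. The total is at most $701\gamma\leq2\delta=\Delta_0$.

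Now let $I$ have height $i\geq1$ and halves $J,J'$. Let $b=(t_1,\dots,t_{d_i})$ be an $I$-walk, and generate $y_J$ independently of $b$ given $(\omega,\sigma_I)$. Then $(\omega,\sigma_I,y_J,t_1)$ has the same distribution as $(\omega,\sigma_I,y_J,t)$.

Put $Z=(\sigma_I,U_J)$. Conditioning on $Z$ instead of $Z_J$ does not increase any entropy, and by \eqref{eq:def} it decreases any entropy by at most $D_i$. So the induction hypothesis gives
\[
H(y_J+e_{t_1}\mid Z)-H(y_J\mid Z)\leq\Delta_{i-1}+D_i\,.
\]
Lemma~\ref{lem:double}, with $\Omega=(\omega,\sigma_I,y_J)$ and $D=D_i$, yields
\[
H(y_J+\hat b\mid Z)-H(y_J\mid Z)\leq d_i\bigl(\Delta_{i-1}+D_i+D_i\log d\bigr).
\]
The vector $x+y_J$ has weight at most $d_{i-1}$, so its entropy is at most $d_{i-1}\log(n+1)\leq d_iD_i/4$. Replacing $y_J$ by $x$ changes each of the two entropies above by at most this amount. For a tuple $U$ of terms determined by $(x,\sigma_I)$, write
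\[
N(U)=H(x+\hat b\mid\sigma_I,U)-H(x\mid\sigma_I,U).
\]
We have shown that
\begin{equation}\label{eq:half}
N(U_J)\leq d_i\bigl(\Delta_{i-1}+\tfrac32D_i+D_i\log d\bigr),
\end{equation}
and the same bound holds for $N(U_{J'})$.

Let $N_0=H(x+\hat b\mid\sigma_I)-H(x\mid\sigma_I)$. Since $U$ is determined by $(x,\sigma_I)$, the chain rule gives
\begin{equation}\label{eq:chain}
N(U)=N_0+H(U\mid x+\hat b,\sigma_I).
\end{equation}
We also have $H(x+\hat b\mid\sigma_I)\geq H(x\mid b,\sigma_I)$. Together with \eqref{eq:def}, this gives
\[
N_0\geq H(b\mid x,\sigma_I)-H(b\mid\sigma_I)\geq H(b\mid\omega,\sigma_I)-d_i\log n\geq-d_iD_i\,.
\]
Since $U_I=(U_J,U_{J'})$, subadditivity of entropy in \eqref{eq:chain} and the bound \eqref{eq:half} imply
\[
N(U_I)\leq N(U_J)+N(U_{J'})-N_0\leq d_i\bigl(2\Delta_{i-1}+D_i(4+2\log d)\bigr)=d_i\Delta_i\,.
\]
Using \eqref{eq:chain} once more, we obtain \eqref{eq:many}.

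Finally, $N(U_I)$ is the sum of the $d_i$ increments of $H(x+e_{t_1}+\dots+e_{t_j}\mid Z_I)$. One of these, say from $j$ to $j+1$, is at most $\Delta_i$. Take $y_I=x+e_{t_1}+\dots+e_{t_j}$. Given $(\omega,\sigma_I,y_I)$, both $t_{j+1}$ and $t$ are uniform on $V_I$. This proves \eqref{eq:one}.
\end{proof}

\subsection{The map $g$}

Take $I=[k]$, and let $b$ be an $I$-walk of length $d$. Write $D_*=D_{\log k}$ and $\Delta_*=\Delta_{\log k}$, so that $D_*\leq\Delta_*/2$. Put $\Delta=9(1+\Delta_*)$. This number satisfies the bound in Theorem~\ref{thm:dec}.

For each value $\sigma$ of $\sigma_I$, define
\[
c(\sigma)=H(U_I\mid x+\hat b,\ \sigma_I=\sigma)+\bigl(n+d\log n-H(x,b\mid\sigma_I=\sigma)\bigr)\geq0\,.
\]
By \eqref{eq:def}, $H(x,b\mid\sigma_I)\geq n-\kappa-D_*+d(\log n-D_*)$. With \eqref{eq:many} and $\kappa\leq d$, this gives
\[
\E\,c(\sigma_I)\leq d(\Delta_*+D_*)+\kappa+D_*+dD_*\leq d\Delta/3\,.
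\]
Also, $\E|\sigma_I|\leq265\gamma k$. By Markov's inequality, some value $\sigma$ has both $c(\sigma)\leq d\Delta$ and $|\sigma|\leq795\gamma k$. Fix this value.

Let $P$ be the distribution of $(x,b)$ given $\sigma_I=\sigma$, and let $Q$ be the uniform distribution on $\cube\times[n]^d$. For $x\in X$, put $U(x)=(T_l(x))_{l\notin\sigma}$. Let $q(\cdot\mid z)$ be the distribution of $U(x)$ under $P$ given $x+\hat b=z$. If this event has probability zero, let $q(\cdot\mid z)$ be any distribution on the tuples $U(x)$. Define
\[
R(x,b)=\begin{cases}q(U(x)\mid x+\hat b)&\text{if $x\in X$ and $b$ avoids all terms in $U(x)$,}\\0&\text{otherwise.}\end{cases}
\]
The function $R$ is positive on the support of $P$. By Jensen's inequality,
\[
\log\E_QR\geq\E_P\log\frac{R\,Q}P=-c(\sigma)\geq-d\Delta\,.
\]
For each $z$, draw a tuple from $q(\cdot\mid z)$, and let $g(z)$ be the AND of its terms. Property (i) always holds. Suppose that the tuple drawn for $z=x+\hat b$ is $U(x)$, and that $b$ avoids its terms. Then $z$ satisfies $g(z)$. So the probability in (ii), averaged over the choice of $g$, is at least $\E_QR$. Some choice of $g$ attains at least the average. \qed

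\section{Proof of Theorem~\ref{thm:main}}

We may assume that $r\leq\log n$, since otherwise \eqref{eq:main} is trivial. Put $\gamma=2^{-19}/r$, and let $k$ be the least power of two with $k\geq3r/\gamma$. Then $k\leq6r/\gamma=O(r^2)$.

Apply Lemma~\ref{lem:cover} with $w=\gamma n$. We get DNFs $\Phi_1,\dots,\Phi_k$ of width $\gamma n$ whose intersection $X$ lies in $\Inv_n^{-1}(1)$ and has density at least $2^{-\kappa}$, where $\kappa=k\log s+1$. Theorem~\ref{thm:dec} gives $d,\Delta,\sigma$ and $g$ with
\begin{equation}\label{eq:par}
\log d=O(\log\log s+\log r\cdot\log\log n),\qquad\Delta=O\bigl(r(\log r)^2\log d\bigr).
\end{equation}
If $d>\sqrt n$, then the first estimate already implies \eqref{eq:main}. So assume that $d\leq\sqrt n$. It suffices to show that $\Delta=\Omega(\log n)$.

Let $Y$ consist of all $x\in X$ for which the event in Theorem~\ref{thm:dec}(ii) has probability at least $2^{-d\Delta-1}$ over $b$. The density $\mu$ of $Y$ is at least $2^{-d\Delta-1}\geq2^{-2d\Delta}$.

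The DNFs with indices in $\sigma$ remain to be handled. For $x\in X$, put $S(x)=\bigcup_{l\in\sigma}\var(T_l(x))$. Then
\[
|S(x)|\leq795\gamma^2kn\leq n/64\,.
\]
Apply Lemma~\ref{lem:pair} to $Y$ and $S$ with $m=\lceil128d\Delta\rceil$. Its event has probability at least
\[
\mu^2(63/64)^{2m}\geq e^{-m/32}e^{-2m/63}\geq2e^{-m/8}.
\]
By Hoeffding's inequality, $\varepsilon$ has fewer than $m/4$ ones with probability at most $e^{-m/8}$. So we can fix $\varepsilon$ with $d'\geq m/4\geq d$ ones for which the event has probability at least $e^{-m/8}\geq2^{-m/4}$. Discard the steps with $\varepsilon_i=0$. For a uniform $x\in\cube$ and a random walk $a$ of length $d'$, we obtain
\begin{equation}\label{eq:second}
\Pr\bigl[x\in Y,\ x+\hat a\in X,\ a\text{ avoids }S(x+\hat a)\bigr]\geq2^{-m/4}.
\end{equation}

Let $b$ be a random walk of length $d$, independent of $(x,a)$, and put $y=x+\hat a+\hat b$. Then $y$ is uniform and independent of $(a,b)$. Moreover, $y+\hat a=x+\hat b$ and $y+\hat b=x+\hat a$. Let $\Ev$ be the event that both of the following hold:
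\begin{itemize}
\item[(A)] $y+\hat a$ satisfies $g(y+\hat a)$, and $b$ avoids $g(y+\hat a)$;
\item[(B)] $y+\hat b\in X$, and $a$ avoids $S(y+\hat b)$.
\end{itemize}
By \eqref{eq:second} and the definition of $Y$,
\[
\Pr[\Ev]\geq2^{-m/4}\cdot2^{-2d\Delta}\geq2^{-35d\Delta}.
\]
Condition (A) implies that $x$ satisfies $g(y+\hat a)$, so $x\in\Phi_l$ for all $l\notin\sigma$. Condition (B) implies that $x$ satisfies $T_l(y+\hat b)$ for all $l\in\sigma$. Hence $\Inv_n(x)=1$ throughout $\Ev$.

Split $b$ into walks $b_1,b_2$, and $a$ into walks $b_3,b_4$, each of length at least $d/2$. A walk avoids a set exactly when both of its parts do. So (A) is the intersection of two events:
\[
\text{``$y+\hat a$ satisfies $g(y+\hat a)$, and $b_2$ avoids it''}\qquad\text{and}\qquad\text{``$b_1$ avoids $g(y+\hat a)$''}.
\]
As functions of $(y,b_1,\dots,b_4)$, the first does not depend on $b_1$, and the second does not depend on $b_2$. In the same way, (B) is the intersection of an event not depending on $b_3$ and an event not depending on $b_4$. (For this, put $S(z)=\emptyset$ when $z\notin X$.) Lemma~\ref{lem:cyl} now gives
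\[
2^{-35d\Delta}\leq2n^{-d/128}.
\]
Thus $\Delta=\Omega(\log n)$, and \eqref{eq:par} yields \eqref{eq:main}. \qed

\section{Conclusion and Open Problems}

Lower bounds for monotone counting circuits use knowledge of the monomials that a circuit can produce. With negated inputs, nothing is known about the contradictory monomials. We have shown that superpolynomial lower bounds still hold as long as the degree stays slightly below $n\log n$. The proof uses only that the accepted inputs are covered by a few intersections of narrow DNFs. For this reason it applies equally to circuits and to nondeterministic branching programs.

Our tradeoff weakens as the size grows. At size $2^{n^\epsilon}$ it gives only a linear bound on the length, and there the bound of~\cite{BSSV} for deterministic programs is stronger. The cause is the factor $\log m$ in Lemma~\ref{lem:double}.

\begin{probl}
Does $h(m)\leq m\,(h(1)+O(D))$ hold in the setting of Lemma~\ref{lem:double}?
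\end{probl}

\begin{probl}
Does size $2^S$ force degree $\Omega(n\log(n/S))$ for circuits with negations deciding $\Inv_n$?
\end{probl}

A flipped bit carries only $\log n$ bits of entropy, so our method cannot pass degree $n\log n$. For oblivious programs, the bound of~\cite{BNS} is larger by another logarithmic factor.

\begin{probl}
Find a function computable in polynomial time whose polynomial-size circuits with negations require degree $\omega(n\log n)$.
\end{probl}

\begin{thebibliography}{99}
\footnotesize

\bibitem{Ajt} M.~Ajtai, A non-linear time lower bound for Boolean branching programs, \emph{Theory of Computing} 1 (2005), 149--176.

\bibitem{BNS} L.~Babai, N.~Nisan and M.~Szegedy, Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs, \emph{J. Comput. Syst. Sci.} 45 (1992), 204--232.

\bibitem{BJS} P.~Beame, T.~S.~Jayram and M.~Saks, Time-space tradeoffs for branching programs, \emph{J. Comput. Syst. Sci.} 63 (2001), 542--572.

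\bibitem{BSSV} P.~Beame, M.~Saks, X.~Sun and E.~Vee, Time-space trade-off lower bounds for randomized computation of decision problems, \emph{J. ACM} 50 (2003), 154--195.

\bibitem{BRS} A.~Borodin, A.~Razborov and R.~Smolensky, On lower bounds for read-$k$-times branching programs, \emph{Comput. Complexity} 3 (1993), 1--18.

\bibitem{CEMP} S.~Cook, J.~Edmonds, V.~Medabalimi and T.~Pitassi, Lower bounds for nondeterministic semantic read-once branching programs, \emph{Proc. ICALP} 2016, 36:1--36:13.

\bibitem{GRSS} M.~G\"o\"os, A.~Riazanov, A.~Sofronova and D.~Sokolov, Top-down lower bounds for depth-four circuits, \emph{Proc. FOCS} 2023.

\bibitem{Hya} L.~Hyafil, On the parallel evaluation of multivariate polynomials, \emph{SIAM J. Comput.} 8 (1979), 120--123.

\bibitem{Juk09} S.~Jukna, A nondeterministic space-time tradeoff for linear codes, \emph{Inform. Process. Lett.} 109 (2009), 286--289.

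\bibitem{Juk12} S.~Jukna, \emph{Boolean Function Complexity: Advances and Frontiers}, Springer, 2012.

\bibitem{Juk15} S.~Jukna, Lower bounds for monotone counting circuits, arXiv preprint, 2015; \emph{Discrete Appl. Math.} 213 (2016).

\bibitem{KV} V.~A.~Kaimanovich and A.~M.~Vershik, Random walks on discrete groups: boundary and entropy, \emph{Ann. Probab.} 11 (1983), 457--490.

\bibitem{Kor} O.~Korten, Top-down lower bounds for all depths, arXiv:2609.38677, 2026.

\bibitem{LN} R.~Lidl and H.~Niederreiter, \emph{Finite Fields}, 2nd ed., Cambridge University Press, 1997.

\bibitem{LWZ} S.~Lovett, K.~Wu and J.~Zhang, Decision list compression by mild random restrictions, \emph{Proc. STOC} 2020.

\bibitem{Raz} R.~Raz, The BNS-Chung criterion for multi-party communication complexity, \emph{Comput. Complexity} 9 (2000), 113--122.

\bibitem{Tao} T.~Tao, Sumset and inverse sumset theory for Shannon entropy, \emph{Combin. Probab. Comput.} 19 (2010), 603--639.

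\bibitem{Val} L.~G.~Valiant, Negation can be exponentially powerful, \emph{Theoret. Comput. Sci.} 12 (1980), 303--314.

\end{thebibliography}

\end{document}
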